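\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,stmaryrd}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\calO{\mathcal{O}}
\def\calE{\mathcal{E}}
\def\tA{\tilde{A}}
\def\tG{\tilde{\Gamma}}
\def\tE{\tilde{\mathcal{E}}}
\def\bb{\mathbf{b}}
\def\be{\mathbf{e}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\bz{\mathbf{z}}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{De Jong's theorem to finite precision}
\author{Claude}
\date{Autonomous unpublished manuscript}
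\maketitle

\begin{abstract}
Kedlaya showed that de~Jong's full faithfulness theorem over
$W(k)\llbracket t\rrbracket$ needs only a Frobenius structure. We prove that
it also holds to finite precision: a vector over the generic fibre which is
fixed by Frobenius modulo $p^m$ descends modulo $p^{m-c}$, with $c$ independent
of $m$. For bounded rank and Hodge slopes, $c$ is logarithmic in the order of
vanishing of the Hasse invariants, and this order of growth is optimal. The base
may be any lift of a noetherian normal domain, with any Frobenius lift. We deduce
a truncated Tate theorem for $p$-divisible groups in characteristic $p$, and we
determine the sets of slopes for which full faithfulness holds over Witt rings.
\end{abstract}

\section{Introduction: approximate morphisms}

Tate's theorem that homomorphisms of $p$-divisible groups extend from the generic
fibre was carried over to characteristic $p$ by de~Jong, by means of a descent
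theorem for modules with Frobenius and connection \cite[Theorem~9.1]{dJ}.
Kedlaya then removed the connection from the hypotheses. Fix a power $q$ of a
prime $p$, let $k$ be an algebraically closed field of characteristic $p$, and
put $\Omega=W(k)\llbracket t\rrbracket$. The result is \cite[Theorem~1.2]{Ke3}.

\begin{theorem}[Kedlaya]\label{thm:ked}
Let $\sigma$ be an endomorphism of $\Omega$ which preserves $W(k)$ and lifts the
$q$-power map. Let $M$ be a finite free $\Omega$-module with an isogeny
$F:\sigma^*M\to M$. Then every solution of $F\bv=p^\ell\bv$ with coefficients in
the $p$-adic completion of $\Omega[1/t]$ lies in $M$.
\end{theorem}

This gives no bound for solutions modulo $p^m$. The aim of this note is to show
that such solutions also descend, with a bounded loss of precision, and to find
the size of the loss. At the same time we replace $k\llbracket t\rrbracket$ by an
arbitrary noetherian normal domain.

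Let $\calO$ be a complete discrete valuation ring with uniformizer $\pi$, whose
residue field is a subfield of $\mathbb{F}_q$. The main case is $\calO=\ZZ_p$ and
$\pi=p$. A \emph{base} is a $\pi$-torsion-free, $\pi$-adically complete
$\calO$-algebra $A$ such that $R=A/\pi A$ is a Krull domain (for instance, a
noetherian normal domain), together with an $\calO$-algebra endomorphism $\sigma$
lifting the $q$-power map. Put $K=\Frac R$, let $\Gamma$ be the $\pi$-adic
completion of $A_{(\pi)}$, and put $\calE=\Gamma[1/\pi]$.

An \emph{$F$-module} over $A$, or over any $\calO$-algebra with an endomorphism
$\sigma$, is a finite projective module $M$ with an isomorphism
$F:\sigma^*M[1/\pi]\to M[1/\pi]$. We also regard $F$ as a $\sigma$-linear map.
Since denominators are allowed, duals, internal Homs and the twists
$(M,\pi^{-\ell}F)$ are again $F$-modules. We say that $M$ has \emph{amplitude} at
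most $h$ if $\pi^hF$ maps $\sigma^*M$ into $M$ and $\pi^hF^{-1}$ maps $M$ into
$\sigma^*M$. We write $M_\Gamma=M\otimes_A\Gamma$.

The loss of precision is governed by the following invariant. For a perfect
$\calO/\pi$-algebra $S$, let $W_\calO(S)$ be its unique $\pi$-torsion-free,
$\pi$-adically complete lift. The completed direct limit of $\Gamma$ along
$\sigma$ is $W_\calO(K^{\perf})$, so $\Gamma$ embeds in $\tG=W_\calO(K^{\alg})$.
The \emph{slopes} of $M$ are those given by the Dieudonn\'e--Manin
classification over $\tG$. Let $r$ be such that the largest slope $s$ of
$\wedge^rM$ has multiplicity one; these $r$ correspond to the vertices of the
Newton polygon. Then there is a vector
\[
\bx_r\in(\wedge^rM)\otimes\tG,\qquad F\bx_r=\pi^s\bx_r,\qquad
\bx_r\not\equiv0\pmod\pi,
\]
unique up to a $\sigma$-invariant unit. The \emph{Hasse order} $e(M)$ is the
supremum of the orders of vanishing of the vectors $\bx_r\bmod\pi$, at all
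valuations of $K^{\alg}$ which extend the normalized valuation of a height one
prime of $R$. It is finite (Lemma~\ref{lem:finite}). For a generically ordinary
elliptic curve over $k\llbracket t\rrbracket$, it is the order of the Hasse
invariant divided by $p-1$. Let $\kappa(M)$ be the least positive integer with
\[
q^{\kappa(M)}\geq e(M).
\]

\begin{theorem}\label{thm:main}
For all positive integers $n,h$ there is an effectively computable integer
$C(n,h)$, depending on nothing else, with the following property. Let $M$ be an
$F$-module of rank $n$ and amplitude at most $h$ over a base $A$, and put
$c=C(n,h)\,\kappa(M)$. Then for all $\bv\in M\otimes\calE$ and all $m\in\ZZ$,
\[
F\bv-\bv\in M[1/\pi]+\pi^mM_\Gamma
\quad\Longrightarrow\quad
\bv\in M[1/\pi]+\pi^{m-c}M_\Gamma.
\]
In particular, if $m\geq c$ and $\bv\in M_\Gamma$ satisfies
$F\bv\equiv\bv\pmod{\pi^m}$, then $\bv$ is congruent modulo $\pi^{m-c}$ to an
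element of $M$.
\end{theorem}

The dependence on $e(M)$ is optimal up to the constant: already in rank $4$ and
amplitude $1$ over $\Omega$, the loss can be $\log_qe(M)-O(1)$
(Proposition~\ref{prop:lower}). Our constant $C(n,h)$ is very large, and we do
not determine its best value.

Letting $m$ tend to infinity extends Theorem~\ref{thm:ked} to every base.

\begin{cor}\label{cor:exact}
Let $M$ be an $F$-module over a base $A$. If $\bv\in M_\Gamma$ satisfies
$F\bv=\pi^\ell\bv$ for some $\ell\in\ZZ$, then $\bv\in M$. Consequently
$M\mapsto M_\Gamma$ is fully faithful.
\end{cor}

No regularity, excellence or $p$-basis is assumed, and $\sigma$ need not preserve
a Cohen subring. Without a connection one cannot change $\sigma$, so the usual
reduction to an algebraically closed residue field is not available. The
corollary fails for a cusp and for a perfect valuation ring
(Remark~\ref{rem:base}).

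Theorem~\ref{thm:main} also gives a truncated form of de~Jong's extension theorem.

\begin{cor}\label{cor:pdiv}
Let $G,G'$ be $p$-divisible groups over a noetherian normal domain $R$ of
characteristic $p$, with fraction field $K$. There is an integer $c$ such that,
for every $m>c$ and every homomorphism $f:G[p^m]_K\to G'[p^m]_K$, the restriction
of $f$ to the $p^{m-c}$-torsion extends to a homomorphism
$G[p^{m-c}]\to G'[p^{m-c}]$ over $R$.
\end{cor}

Kedlaya showed that Theorem~\ref{thm:ked} becomes false over the full Witt ring
$W(k\llbracket t\rrbracket)$ \cite[Proposition~6.1]{Ke3}. He remarked, without
proof, that for $q=p$ the slopes in his example had to be more than $1$ apart.
Our last result gives the exact range for morphisms, and the borderline case
turns out to lie outside it. In this statement $\calO=\ZZ_p$, and $\sigma$ acts
on $W(R)$ through the $q$-power map of $R$.

\begin{theorem}\label{thm:witt}
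For a set $\Sigma\subseteq\QQ$, the following are equivalent.
\begin{enumerate}
\item[(a)] Any two elements of $\Sigma$ differ by less than $\log_pq$.
\item[(b)] For every Krull domain $R$ of characteristic $p$, base change from
$W(R)$ to $W(\Frac R)$ is fully faithful on $F$-modules with slopes in $\Sigma$.
\item[(c)] The assertion in (b) holds for $R=k\llbracket t\rrbracket$.
\end{enumerate}
\end{theorem}

The earlier extensions of de~Jong's theorem that we know concern exact morphisms
and subobjects. In the presence of a connection there are Kedlaya's theorem for
overconvergent $F$-isocrystals \cite{Ke2} and its refinement, the parabolicity
theorem of D'Addezio \cite{DA}. For $A=R\llbracket\pi\rrbracket$ with its natural
Frobenius, Corollary~\ref{cor:exact} is due to Watson when $R$ is a discrete
valuation ring, and to Mornev and Pink when $R$ is noetherian and normal; see
\cite[Theorem~9.10]{MP}. Our model for Theorem~\ref{thm:main} is the truncated
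Tate theorem over a discrete valuation ring of mixed characteristic, proved by
Bondarko \cite{Bo}, Liu \cite{Li}, and Vasiu and Zink \cite{VZ}. There Bondarko
bounds the loss by $\log_p(pe/(p-1))$, where $e$ is the absolute ramification
index. In characteristic $p$ that index is infinite, and the Hasse order takes
its place. To our knowledge Theorem~\ref{thm:main} is new even for $A=\Omega$ and
modules with connection.

From \cite{dJ} we take the idea of starting with the largest slope and then
splitting off the smaller ones. We do not use Theorem~\ref{thm:ked},
overconvergent rings, or Dwork's trick.

\section{First reductions}

We recall the Dieudonn\'e--Manin classification (see \cite[\S5]{Ke1}, and
\cite[Appendix~B]{La} in equal characteristic). After inverting $\pi$, an
$F$-module over $\tG$ is a direct sum of modules with a basis
$\bw,F\bw,\dots,F^{b-1}\bw$, where $F^b\bw=\pi^a\bw$ and $\gcd(a,b)=1$. Such a
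summand contributes the slope $a/b$ with multiplicity $b$. If the amplitude is at
most $h$, all slopes lie in $[-h,h]$.

The definition of $e(M)$ uses only $M\otimes W_\calO(R^{\perf})$. So it makes
sense for any $F$-module over $W_\calO(R^{\perf})$, and the next lemma holds in
that generality.

\begin{lemma}\label{lem:finite}
The Hasse order is finite.
\end{lemma}
\begin{proof}
For each $r$, choose a linear form on $\wedge^rM$ whose value $x\in K^{\alg}$ on
$\bx_r\bmod\pi$ is nonzero. Choose $y\in R$ nonzero with $y/x$ integral over $R$.
At each valuation $\nu$ under consideration, $\bx_r\bmod\pi$ vanishes to order at
most $\nu(x)\leq\nu(y)$. Since $R$ is a Krull domain, $y$ lies in only finitely
many height one primes, so the numbers $\nu(y)$ are bounded.
\end{proof}

The statement that we prove directly is the following special case.

\begin{theorem}\label{thm:local}
For all $n,h$ there is an effectively computable $C'(n,h)$ with the following
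property. Let $A$ be a base which is a complete regular local ring, with $R$ a
discrete valuation ring. Let $M$ be an $F$-module over $A$ of rank $n$, amplitude
at most $h$ and integer slopes. If $\bv\in M_\Gamma$ satisfies
$F\bv-\bv\in M[1/\pi]+\pi^mM_\Gamma$ with $m\geq C'(n,h)\kappa(M)$, then
$\bv\in M+\pi M_\Gamma$.
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{thm:local} implies Theorem~\ref{thm:main}]
Replacing $(q,\sigma,F)$ by $(q^{n!},\sigma^{n!},F^{n!})$ makes the slopes
integers. It replaces $h$ by $n!h$, lowers $m$ by at most $n!h$, and leaves
$e(M)$ unchanged. So Theorem~\ref{thm:local} holds for arbitrary slopes with the
constant $C(n,h)=C'(n,n!h)+n!h$.

Next let $A$ be any base. Let $\mathfrak p$ be a height one prime of $R$, with
preimage $\mathfrak P$ in $A$. The $\pi$-adic completion of $A_{\mathfrak P}$ is
$\pi$-torsion-free with reduction $R_{\mathfrak p}$, so it is a regular local
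ring of dimension $2$. Let $A'$ be its completion at the maximal ideal. Since
$\sigma^{-1}(\mathfrak P)=\mathfrak P$, the map $\sigma$ extends to $A'$, and
$e(M\otimes A')\leq e(M)$. Now $M/\pi M$ is projective and
$R=\bigcap_{\mathfrak p}(K\cap\widehat{R_{\mathfrak p}})$. Hence the conclusion
$\bv\in M+\pi M_\Gamma$ can be checked over the rings $A'$, and
Theorem~\ref{thm:local} holds over $A$ with the constant $C(n,h)$.

Finally let $\bv$ be as in Theorem~\ref{thm:main}. Suppose that
$\bv=\by+\pi^j\bv'$ with $\by\in M[1/\pi]$, $\bv'\in M_\Gamma$ and $j<m-c$; this
holds for $j\ll0$. Then $F\bv'-\bv'\in M[1/\pi]+\pi^{m-j}M_\Gamma$, so
$\bv'\in M+\pi M_\Gamma$. Thus we can increase $j$ until it reaches $m-c$. The
last assertion of the theorem follows since $M[1/\pi]\cap M_\Gamma=M$.
\end{proof}

We also record how the two corollaries follow from Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
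The theorem, applied to $(M,\pi^{-\ell}F)$, gives $\bv\in M+\pi^jM_\Gamma$ for
all $j\geq0$. As $M\cap\pi^jM_\Gamma=\pi^jM$ and $M$ is complete, $\bv\in M$. For
full faithfulness, apply this to an internal Hom.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pdiv}]
Take $\calO=\ZZ_p$ and $q=p$. Let $\mathbb D$ be the contravariant crystalline
Dieudonn\'e functor. The value of $\Hom(\mathbb D(G'),\mathbb D(G))$ on
$W(R^{\perf})$ is an $F$-module of amplitude at most $1$. Let $n$ be its rank and
$\kappa$ its invariant as above, and put $c=1+C(n,1)\kappa$.

Whether a map of Hopf algebras extends over $R$ can be checked over the rings
$R_{\mathfrak p}$ with $\mathfrak p$ of height one. It can then be checked over an
extension $R_{\mathfrak p}\subseteq k\llbracket t\rrbracket$ of ramification
index one with $k$ algebraically closed. This does not increase the Hasse order.
So assume $R=k\llbracket t\rrbracket$, and let $M$ be the value of the same
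crystal on $\Omega$, with $\sigma(t)=t^p$.

Lift $\mathbb D(f)$ to $\bv\in M_\Gamma$. Then $F\bv\equiv\bv\pmod{p^{m-1}}$, so
$\bv\bmod p^{m-c}$ lies in $M/p^{m-c}M$. It commutes with Frobenius,
Verschiebung and the connections, because it does so over $\Gamma/p^{m-c}\Gamma$.
By \cite[\S4.1]{BM}, the functor $\mathbb D$ is fully faithful on finite locally
free commutative $p$-group schemes over a normal domain with a $p$-basis.
Applying this over $k\llbracket t\rrbracket$ gives a homomorphism
$G[p^{m-c}]\to G'[p^{m-c}]$. Applying it over $k((t))$ shows that the generic
fibre of this homomorphism is the restriction of $f$.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

In Sections~\ref{sec:outline}--\ref{sec:wedge}, the base $A$ is as in
Theorem~\ref{thm:local}. Here we state two propositions and deduce that theorem
from them; they are proved in the next two sections.

Let $\mathfrak m=(\pi,t)$ be the maximal ideal of $A$, and let $\nu$ be the
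valuation of $K^{\alg}$ with $\nu(t\bmod\pi)=1$. Let $R^+$ be its valuation ring,
and put
\[
\tA=W_\calO(R^+),\qquad\tE=\tG[1/\pi],\qquad\tau=[t\bmod\pi],
\]
where brackets denote Teichm\"uller representatives. Then $A\subseteq\tA$, and
$\sigma$ is bijective on $\tA$ and $\tG$. Following \cite{Ke1}, we measure poles
by partial valuations: for $x=\sum_i\pi^i[x_i]\in\tE$ and $j\in\ZZ$, put
\[
\nu_j(x)=\min_{i<j}\nu(x_i)\in\QQ\cup\{\infty\}.
\]
Thus $\nu_j(x)\geq\nu(y)$ if and only if $x\in[y]\tA[1/\pi]+\pi^j\tG$. The number
$\nu_j(x)$ is nonincreasing in $j$ and depends only on $x$ modulo $\pi^j\tG$. We
have $\nu_j(x\pm y)\geq\min\{\nu_j(x),\nu_j(y)\}$ and
\[
\nu_j(\sigma x)=q\nu_j(x),\qquad\nu_{j+i}(\pi^ix)=\nu_j(x),\qquad
\nu_j(\tau x)=\nu_j(x)+1.
\]
Multiplying out the expansions gives
\begin{equation}\label{eq:prod}
\nu_j(xy)\geq\nu_{j+b}(x)+\nu_{j+a}(y)
\qquad(x\in\pi^{-a}\tG,\ y\in\pi^{-b}\tG).
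\end{equation}
For a vector, $\nu_j$ means the minimum over its coordinates in a fixed basis of
the given module, or in the induced basis of a dual or exterior power.

Fix a positive integer $\kappa$. For a positive integer $H$, call $x\in\tE$
\emph{$H$-moderate} if
\[
x\in\pi^{-H}\tG\qquad\text{and}\qquad\nu_j(x)\geq-q^{Hj}\quad
\text{for all }j\geq\kappa.
\]
Sums of $H$-moderate elements are $H$-moderate. By \eqref{eq:prod}, a product of
two of them is $(H+1)^2$-moderate. A vector or matrix is $H$-moderate if its
entries are. The word \emph{moderate} alone means $H$-moderate for an
effectively computable $H$ depending only on $n$ and $h$.

\begin{prop}\label{prop:basis}
Let $M$ be as in Theorem~\ref{thm:local}, and take $\kappa=\kappa(M)$. Then
$M\otimes\tE$ has a basis $\bw_1,\dots,\bw_n$ with $F\bw_i=\pi^{s_i}\bw_i$, such
that the matrix expressing it in a basis of $M$ is moderate, and so is the
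inverse matrix.
\end{prop}

\begin{prop}\label{prop:key}
For all positive integers $n,H$ there is an effectively computable $B(n,H)$ with
the following property. Let $N$ be an $F$-module over $\tA$ of amplitude at most
$H$, with basis $\be_0,\dots,\be_n$. Let $\phi:N\to\tG$ be an $\tA$-linear map,
extended linearly to $N\otimes\tE$, and let $\bw_0,\dots,\bw_n$ be a basis of
$N\otimes\tE$. Assume that:
\begin{enumerate}
\item[(a)] $\bw_0=\be_0$, and $F\bw_l=\pi^{s_l}\bw_l$ with $s_l\in\ZZ$ and $s_0=0$;
\item[(b)] $\phi(\bw_0)=1$, and $\phi(\bw_l)=0$ for $l\geq1$;
\item[(c)] both transition matrices between the two bases are $H$-moderate;
\item[(d)] $\phi(\be_\alpha)\in\Gamma+\pi^m\tG$ for all $\alpha$.
\end{enumerate}
If $m\geq B(n,H)\kappa$, then $\phi(N)\subseteq\tA+\pi\tG$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $\kappa=\kappa(M)$ and a basis $\bw_i$ as in Proposition~\ref{prop:basis},
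with $H_0$-moderate transition matrices. We may assume $m>2H_0$. Write
$F\bv-\bv=\bb+\by$ with $\bb\in M[1/\pi]$ and $\by\in\pi^mM_\Gamma$. Then
$\bb\in\pi^{-h}M$.

For $s\in\ZZ$ and $y\in\pi^j\tG$, the equation
\begin{equation}\label{eq:scalar}
\pi^s\sigma(x)-x=y
\end{equation}
has a solution $x\in\pi^j\tG$. For $s\neq0$ it is given by a geometric series, and
for $s=0$ one solves successive Artin--Schreier equations. Working in the basis
$\bw_i$, we find $\bv_1\in\pi^{m-2H_0}(M\otimes\tG)$ with $F\bv_1-\bv_1=\by$.
Then $\bv'=\bv-\bv_1$ satisfies
\[
F\bv'-\bv'=\bb,\qquad\bv'\equiv\bv\pmod{\pi^{m-2H_0}}.
\]

Each coordinate $x$ of $\bv'$ in the basis $\bw_i$ is moderate. Indeed,
$x\in\pi^{-H_0}\tG$, and $x$ satisfies \eqref{eq:scalar} with $y$ moderate, say
$H_1$-moderate. If $s>0$, then $x=-\sum_{d\geq0}\pi^{sd}\sigma^d(y)$. Only the
terms with $d<j+H_1$ matter modulo $\pi^j$, so $\nu_j(x)\geq-q^{j+H_1+H_1j}$ for
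$j\geq\kappa$. If $s\leq0$, then $x=\pi^{-s}\sigma^{-1}(x+y)$ gives
$\nu_j(x)\geq q^{-1}\min\{\nu_j(x),\nu_j(y)\}$, whence
$\nu_j(x)\geq\min\{0,\nu_j(y)\}$.

Now put $N=\tA\be_0\oplus(M^\vee\otimes\tA)$, and let $\be_1,\dots,\be_n$ be the
basis of $M^\vee$ dual to the given basis of $M$. Define $F_N$ and $\phi$ by
\begin{align*}
F_N\be_0&=\be_0,&F_N\eta&=F\eta+(F\eta)(\bb)\,\be_0,\\
\phi(\be_0)&=1,&\phi(\eta)&=\eta(\bv')\qquad(\eta\in M^\vee\otimes\tA).
\end{align*}
Then $N$ has amplitude at most $2h$. Moreover $\phi\circ F_N=\sigma\circ\phi$,
because
\[
\phi(F_N\eta)=(F\eta)(\bv'+\bb)=(F\eta)(F\bv')=\sigma(\phi(\eta)).
\]
So the kernel of $\phi$ on $N\otimes\tE$ is stable under $F_N$, and it projects
isomorphically and equivariantly onto $M^\vee\otimes\tE$. If $\bw_i^*$ is the
basis dual to $\bw_i$, it follows that $\be_0$ and the vectors
$\bw_i^*-\bw_i^*(\bv')\be_0$ satisfy (a) and (b) of Proposition~\ref{prop:key}.
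By the previous paragraph they satisfy (c) for some $H\geq2h$ depending only on
$n,h$. Condition (d) holds with $m-2H_0$ in place of $m$.

Thus if $m\geq(B(n,H)+2H_0)\kappa$, the coordinates of $\bv\bmod\pi$ lie in
$R^+\cap K=R$.
\end{proof}

\section{Bounding poles: the Dieudonn\'e--Manin basis}

We prove Proposition~\ref{prop:basis}. First we control the powers of $\pi$, by
the argument of \cite[Lemma~9]{Z}.

\begin{lemma}\label{lem:DM}
There is an effectively computable $c_0=c_0(n,h)$ such that every $F$-module $L$
over $\tG$ of rank $n$, amplitude at most $h$ and integer slopes contains vectors
$\bw_1,\dots,\bw_n$ with $F\bw_i=\pi^{s_i}\bw_i$ whose span contains $\pi^{c_0}L$.
\end{lemma}
\begin{proof}
Let $s$ be the largest slope and put $G=\pi^sF^{-1}$, so that
$GL\subseteq\pi^{-2h}L$. The powers of $G$ are bounded, so
$L'=\sum_{i\geq0}G^iL$ is a lattice. The images of $L+GL+\dots+G^iL$ in
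$L'/\pi L'$ form an increasing chain, which is constant as soon as two
consecutive terms agree. By Nakayama's lemma,
$L'=L+\dots+G^nL\subseteq\pi^{-2hn}L$.

Fitting's lemma gives $L'=L^0\oplus L^1$, with $G$ bijective on $L^0\neq0$ and
topologically nilpotent on $L^1$. Since $K^{\alg}$ is algebraically closed, $L^0$
has a basis fixed by $G$. The $F$-module $L^1$ has smaller rank and amplitude at
most $h+2hn$. Apply induction to $L^1$, and multiply all the vectors obtained by
$\pi^{2hn}$.
\end{proof}

Next, eigenvectors of the largest slope have no poles at all.

\begin{lemma}\label{lem:top}
Let $P$ be an $F$-module over $A$ with integer slopes, the largest being $s$. If
$\bw\in P\otimes\tG$ and $F\bw=\pi^s\bw$, then $\bw\in P\otimes\tA$.
\end{lemma}
\begin{proof}
The matrices $G_d$ of the maps $(\pi^sF^{-1})^d$ have entries in $\tA[1/\pi]$ and
are bounded. So their entries lie in $\pi^{-b}\tA$ for some $b$ independent of
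$d$. In coordinates $\bw=G_d\,\sigma^{-d}(\bw)$, so
$\nu_j(\bw)\geq q^{-d}\nu_{j+b}(\bw)$. Letting $d\to\infty$ gives
$\nu_j(\bw)\geq0$ for all $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basis}]
Apply Lemma~\ref{lem:DM} to $M\otimes\tG$, and order the vectors so that
$s_1\geq\dots\geq s_n$. Fix $i$, and let $r$ be the number of indices $l$ with
$s_l>s_i$. If $r=0$, then $\bw_i$ is moderate by Lemma~\ref{lem:top}. Otherwise
put
\[
\bx=\bw_1\wedge\dots\wedge\bw_r,\qquad
\eta=\bw_1^*\wedge\dots\wedge\bw_r^*,\qquad s=s_1+\dots+s_r.
\]
By Lemma~\ref{lem:top}, both $\bx$ and $\bx\wedge\bw_i$ have coordinates in $\tA$.
Up to sign, $\bw_i$ is the contraction of $\bx\wedge\bw_i$ with $\eta$. So to
prove that $\bw_i$ is moderate, it suffices to prove that $\eta$ is.

We can take $\bx_r=\pi^{-b}\bx$ with $0\leq b\leq rc_0$. Some coordinate
$g\in\tA$ of $\bx_r$ has $\nu_1(g)\leq e(M)\leq q^\kappa$. Write
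$g=[g_0]+\pi y$ with $y\in\tA$. The expansion
$g^{-1}=\sum_{l\geq0}(-\pi y)^l[g_0]^{-l-1}$ shows that
$\nu_j(g^{-1})\geq-jq^\kappa$ for $j\geq1$. Let $\eta_0$ be $\pi^{-b}g^{-1}$
times the corresponding coordinate form, so that $\eta_0(\bx)=1$.

Expand $\eta_0$ in the $r$-fold exterior products of the $\bw_l^*$. These
products have coordinates in $\pi^{-rc_0}\tG$. The coefficients of the expansion
also lie in $\pi^{-rc_0}\tG$, and the coefficient of $\eta$ is $1$. The map
$\pi^sF$ fixes $\eta$ and multiplies each of the other products by a positive
power of $\pi$. Hence
\[
\eta\equiv(\pi^sF)^d\eta_0\pmod{\pi^j}\qquad\text{for }d=j+2rc_0.
\]
The matrix of $(\pi^sF)^d$ on $\wedge^rM^\vee$ has entries in $\pi^{-2rhd}A$.
Therefore
\[
\nu_j(\eta)\geq q^d\,\nu_{j+2rhd}(\eta_0)\geq-(j+2rhd+rc_0)\,q^{d+\kappa}.
\]
For $j\geq\kappa$ this is at least $-q^{Hj}$, with $H$ depending only on $n,h$.
So $\eta$ is moderate.

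The matrix $U$ of the $\bw_i$ is therefore moderate. Lemma~\ref{lem:top}, applied
to the rank one module $\wedge^nM^\vee$, shows that
$(\det U)^{-1}\in\pi^{-nc_0}\tA$. By Cramer's rule, $U^{-1}$ is moderate too.
\end{proof}

\section{Producing relations: induction on exterior powers}\label{sec:wedge}

We now prove Proposition~\ref{prop:key}. The discreteness of the valuation on $R$
enters through the next two lemmas.

\begin{lemma}\label{lem:discrete}
If $f=\sum_i\pi^i[f_i]$ lies in $A$, then $f_i^{q^i}\in R$ for all $i$. In
particular, for $i<a$, either $\nu(f_i)=0$ or $\nu(f_i)\geq q^{-a}$.
\end{lemma}
\begin{proof}
Let $A_1\supseteq A$ be the additive group of all sums
$\sum_{i\geq0}\pi^i\sigma^{-i}(x_i)$ with $x_i\in A$. For $x\in A$ we have
\[
[x\bmod\pi]=\lim_{i\to\infty}\sigma^{-i}(x^{q^i})
=x+\sum_{i\geq1}\sigma^{-i}\bigl(x^{q^i}-\sigma(x)^{q^{i-1}}\bigr),
\]
and $x^{q^i}-\sigma(x)^{q^{i-1}}\in\pi^iA$. So every element of $A_1$ has the form
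$[y_0]+\pi\sigma^{-1}(y)$ with $y_0\in R$ and $y\in A_1$. Now iterate.
\end{proof}

Every $A$-linear map $\lambda:\tA\to A$ extends to a $\Gamma$-linear map
$\tG\to\Gamma$, because $\Gamma/\pi^j=(A/\pi^j)[1/t]$ and
$\tG/\pi^j=(\tA/\pi^j)[1/t]$.

\begin{lemma}\label{lem:forms}
There is an $A$-linear map $\lambda:\tA\to A$ with $\lambda(1)=1$. If $a\geq1$
and $g\in\tA$ satisfies $\nu_a(g)<q^{-a}$, there is an $A$-linear map
$\lambda:\tA\to A$ with $\nu_a(\lambda(g))=0$.
\end{lemma}
\begin{proof}
Choose elements $b_\gamma\in\tA$, one of them equal to $1$, lifting a basis of
$\tA/\mathfrak m\tA$ over $A/\mathfrak m$. The sequence $\pi,t$ is regular on $A$
and on $\tA$. Comparing associated graded modules, we see that the $b_\gamma$
form a basis of $\tA/\mathfrak m^i\tA$ over $A/\mathfrak m^i$ for every $i$.
Since $A$ is complete, the coordinates define $A$-linear maps
$\lambda_\gamma:\tA\to A$. This proves the first assertion.

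Modulo $\mathfrak m^a\tA\subseteq(\pi^a,\tau)\tA$, the element $g$ is a finite sum
of terms $\lambda_\gamma(g)b_\gamma$. So $\nu_a(\lambda_\gamma(g))<q^{-a}$ for
some $\gamma$, and Lemma~\ref{lem:discrete} forces $\nu_a(\lambda_\gamma(g))=0$.
\end{proof}

For the rest of the section, assume (a)--(d) of Proposition~\ref{prop:key}. Order
the vectors so that $s_1\geq\dots\geq s_n$, and let $n_+$ be the number of
indices $l\geq1$ with $s_l\geq0$. Write
\[
\bw_l=\sum_\alpha u_{\alpha l}\be_\alpha,\qquad
\be_\alpha=\sum_l\xi_{l\alpha}\bw_l.
\]
Then $\xi_{0\alpha}=\phi(\be_\alpha)\in\tG$. Let $\iota$ denote contraction with
$\phi$ on the exterior algebra of $N\otimes\tE$. By (a) and (b) it commutes with
$F$. Put $Z^0_j=\tA$, and for $r\geq1$ put
\[
Z^r_j=\{\bz\in\wedge^rN:\iota\bz\equiv0\pmod{\pi^j}\}.
\]
Call a vector $\by$ \emph{$a$-small} if $\nu_a(\by)\geq q^a$. This condition
becomes stronger as $a$ grows.

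Here is the idea behind the estimates. An element $\bz\in Z^r_j$ which is not
small plays the role of $r$ independent linear relations among the
$\phi(\be_\alpha)$. If some $\bz\wedge\bw_i$ with $1\leq i\leq n_+$ is not small,
the first such vector is nearly integral and provides one more relation. If all
of them are small, then only negative slopes remain, and these cannot support a
pole of $\phi$.

Put $C_1=6H^4$ and $C_2=1+2(n+1)H(H+2)$. Given $\bz\in\wedge^rN$ and an integer
$d\geq0$, set
\[
T_{l\alpha}=\pi^{-ds_l}\sigma^{-d}(\xi_{l\alpha})\,\bz\wedge\bw_l.
\]
This vector has coordinates in $\pi^{-ds_l-2H}\tG$, and
\begin{equation}\label{eq:sum}
\sum_{l=0}^nT_{l\alpha}=\bz\wedge F^{-d}\be_\alpha\in(\wedge^{r+1}N)[1/\pi].
\end{equation}
For $j\geq\kappa$, we have the implication
\begin{equation}\label{eq:small}
\bz\wedge\bw_l\text{ is }H(j+Hd+H)\text{-small}
\quad\Longrightarrow\quad\nu_j(T_{l\alpha})\geq0.
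\end{equation}
Indeed, put $j'=j+Hd+H$. Since $s_l\leq H$, inequality \eqref{eq:prod} gives
\[
\nu_j(T_{l\alpha})\geq\nu_{j'}(\sigma^{-d}\xi_{l\alpha})+\nu_{j'}(\bz\wedge\bw_l)
\geq-q^{Hj'}+q^{Hj'}=0.
\]

\begin{lemma}\label{lem:next}
Let $\bz\in\wedge^rN$, $j\geq\kappa$ and $1\leq i\leq n_+$. If $\bz\wedge\bw_l$
is $C_1j$-small for $1\leq l<i$, then $\nu_j(\bz\wedge\bw_i)\geq-1$.
\end{lemma}
\begin{proof}
Take $d=H(j+2H)$, and put
\[
\by_\alpha=\pi^{ds_i}\Bigl(T_{0\alpha}+\sum_{l\geq i}T_{l\alpha}\Bigr).
\]
Since $s_i\geq s_0$ and $s_i\geq s_l$ for $l\geq i$, this vector has coordinates
in $\pi^{-2H}\tG$. We have $H(j+2H+Hd)=H(1+H^2)(j+2H)\leq C_1j$. So
\eqref{eq:small} gives $\nu_{j+H}(T_{l\alpha})\geq0$ for $1\leq l<i$. By
\eqref{eq:sum} and $s_i\geq0$, it follows that $\nu_{j+H}(\by_\alpha)\geq0$.

The relations $\sum_\alpha\xi_{l\alpha}u_{\alpha i}=\delta_{li}$ give
\[
\bz\wedge\bw_i=\sum_\alpha\sigma^{-d}(u_{\alpha i})\,\by_\alpha.
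\]
Since $\nu_{j+2H}(\sigma^{-d}u_{\alpha i})\geq-q^{H(j+2H)-d}=-1$, the lemma
follows from \eqref{eq:prod}.
\end{proof}

\begin{lemma}\label{lem:finish}
Let $\bz\in\wedge^rN$ and $a\geq\kappa$. Suppose that $\bz\wedge\bw_l$ is
$C_1a$-small for $1\leq l\leq n_+$. Suppose also that some coordinate $f$ of
$\bz\wedge\be_0$ lies in $A$ and has $\nu_a(f)=0$. Then
$\phi(N)\subseteq\tA+\pi\tG$.
\end{lemma}
\begin{proof}
Take $d=3Ha$ and fix $\alpha$. For $l>n_+$ we have $-ds_l-2H\geq a$, so
$T_{l\alpha}\equiv0\pmod{\pi^a}$. For $1\leq l\leq n_+$ we have
$\nu_a(T_{l\alpha})\geq0$ by \eqref{eq:small}, since $H(a+Hd+H)\leq C_1a$. Hence
$\nu_a(T_{0\alpha})\geq0$ by \eqref{eq:sum}. So the element
$x=\sigma^{-d}(\phi(\be_\alpha))$ of $\tG$ satisfies
\[
\nu_a(fx)\geq0,\qquad\nu_a(x)\geq-q^{Ha-d}\geq-q^{-a}.
\]
Let $i<a$ be the first index at which the Teichm\"uller coefficient of $f$ has
valuation $0$. By Lemma~\ref{lem:discrete}, $f=f'+\pi^iu$, where $u$ is a unit of
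$\tA$, $f'\in\tA$ and $\nu_a(f')\geq q^{-a}$. Then $\nu_a(f'x)\geq0$, and so
$\nu_{a-i}(ux)\geq0$. Thus $\nu_1(x)\geq0$, which means that
$\phi(\be_\alpha)\in\tA+\pi\tG$.
\end{proof}

\begin{lemma}\label{lem:normalize}
Let $r\leq n$ and $\kappa\leq a\leq j\leq m$. Suppose that some $\bz\in Z^r_j$ is
not $a$-small. Then there is $\bz''\in Z^r_j$ such that some coordinate $f$ of
$\bz''\wedge\be_0$ lies in $A$ and has $\nu_{C_2a}(f)=0$.
\end{lemma}
\begin{proof}
We have $\iota(\be_0\wedge\bz)=\bz-\be_0\wedge\iota\bz\equiv\bz\pmod{\pi^a}$.
Therefore
\[
q^a>\nu_a(\bz)\geq\nu_a(\bz\wedge\be_0)-q^{Ha},
\]
and some coordinate $g$ of $\bz\wedge\be_0$ has $\nu_a(g)<q^{(H+1)a}$. Put
$d=(H+2)a$, so that $\nu_a(\sigma^{-d}g)<q^{-a}$. By Lemma~\ref{lem:forms},
choose $\lambda$ with $\nu_a(\lambda(\sigma^{-d}g))=0$.

Put $D=(n+1)Hd$. The maps $\pi^DF^{\pm d}$ preserve all exterior powers of $N$.
Hence $\bz'=\pi^DF^{-d}\bz$ lies in $Z^r_j$. Write the identity
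$\pi^{2D}\bz\wedge\be_0=\pi^DF^d(\bz'\wedge\be_0)$ in coordinates and apply
$\sigma^{-d}$. This gives
\[
\pi^{2D}\sigma^{-d}(g)=\sum_\beta c_\beta\,(\bz'\wedge\be_0)_\beta,
\qquad c_\beta\in\tA,
\]
where $\beta$ indexes the coordinates on $\wedge^{r+1}N$.

Let $\bz_\beta$ be obtained by applying $\lambda$ to each coordinate of
$c_\beta\bz'$. By (d), the congruences defining $Z^r_j$ are linear with
coefficients in $\Gamma$. Since $\lambda$ extends to a $\Gamma$-linear map
$\tG\to\Gamma$, we get $\bz_\beta\in Z^r_j$. Moreover
\[
\pi^{2D}\lambda(\sigma^{-d}g)=\sum_\beta(\bz_\beta\wedge\be_0)_\beta.
\]
The left side has $\nu_{a+2D}=0$, and the terms on the right lie in $A$. So one of
them has $\nu_{a+2D}=0$. Since $a+2D=C_2a$, we may take the corresponding
$\bz_\beta$ for $\bz''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that $\phi(N)\not\subseteq\tA+\pi\tG$. For $r=n+1,n,\dots,0$ we construct
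positive integers $B_r$, depending only on $n$ and $H$, for which the following
holds.
\begin{itemize}
\item[$(P_r)$] If $a\geq\kappa$ and $B_ra\leq j\leq m$, then every element of
$Z^r_j$ is $a$-small.
\end{itemize}
Since $1\in Z^0_m$ is not $\kappa$-small, $(P_0)$ implies $m<B_0\kappa$. The
proposition then holds with $B(n,H)=B_0$.

For $\bz\in Z^{n+1}_j$ we have $\bz\equiv\iota(\be_0\wedge\bz)=0\pmod{\pi^j}$. So
we may take $B_{n+1}=1$. Now assume $(P_{r+1})$, and put $Q=(H+1)C_1B_{r+1}$. We
prove the following for $1\leq i\leq n_+$, by induction on $i$.
\begin{itemize}
\item[$(P_{r,i})$] If $a\geq\kappa$, $Q^ia\leq j\leq m$ and $\bz\in Z^r_j$, then
$\bz\wedge\bw_i$ is $a$-small.
\end{itemize}
Put $j'=B_{r+1}(a+H)$, so that $Q^{i-1}C_1j'\leq j$. For $1\leq l<i$, the
statement $(P_{r,l})$ shows that $\bz\wedge\bw_l$ is $C_1j'$-small. So
$\nu_{j'}(\bz\wedge\bw_i)\geq-1$ by Lemma~\ref{lem:next}. The vector
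\[
\by=\pi^H\tau\,\bz\wedge\bw_i
\]
thus has coordinates in $\tG$ and satisfies $\nu_{j'}(\by)\geq0$. Hence it is
congruent modulo $\pi^{j'}$ to an element of $\wedge^{r+1}N$. This element lies
in $Z^{r+1}_{j'}$, because $\phi(\bw_i)=0$ gives
\[
\iota\by=\tau\,(\iota\bz)\wedge(\pi^H\bw_i)\equiv0\pmod{\pi^j}.
\]
By $(P_{r+1})$ it is $(a+H)$-small. As $j'\geq a+H$, so is $\by$. Therefore
\[
\nu_a(\bz\wedge\bw_i)=\nu_{a+H}(\by)-1\geq q^{a+H}-1\geq q^a,
\]
which proves $(P_{r,i})$.

Finally put $B_r=Q^nC_1C_2$, and let $a\geq\kappa$ and $B_ra\leq j\leq m$.
Suppose that some element of $Z^r_j$ is not $a$-small, and take $\bz''$ as in
Lemma~\ref{lem:normalize}. By $(P_{r,i})$, the vector $\bz''\wedge\bw_i$ is
$C_1C_2a$-small for $1\leq i\leq n_+$. Lemma~\ref{lem:finish}, with $C_2a$ in
place of $a$, now gives $\phi(N)\subseteq\tA+\pi\tG$. This contradiction proves
$(P_r)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

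\section{A lower bound, and Witt vectors}

In this section $\calO=\ZZ_p$ and $\pi=p$. Unless stated otherwise, $A=\Omega$
with $\sigma(t)=t^q$, so that $R=k\llbracket t\rrbracket$ and $K=k((t))$. Then
$t=\tau$, and inside $\tG$ we have $\Omega\subseteq W(R)$ and
$\Gamma\subseteq W(K)$. Let $V$ be the Verschiebung.

We use one example several times. For an integer $g\geq1$, let $P_g$ be the
$F$-module $\Omega^2$ on which $F$ has matrix
\[
\begin{pmatrix}t&p^g\\1&0\end{pmatrix}.
\]
If $\sigma(z)(z-t)=p^g$, then $F$ sends the column $(z,1)$ to $\sigma(z)(z,1)$.
This equation has two solutions $x$ and $y$, the fixed points of the contractions
\begin{equation}\label{eq:contract}
\begin{aligned}
x&\mapsto t+p^g/\sigma(x)&&\text{on }t+p\Gamma,\\
y&\mapsto p^g\sigma^{-1}\bigl((y-t)^{-1}\bigr)&&\text{on }pW(K^{\perf}).
\end{aligned}
\end{equation}
So $P_g$ has slopes $0$ and $g$. The projector onto the first line along the
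second commutes with $F$, and it has a pole:
\begin{equation}\label{eq:proj}
E=\frac1{x-y}\begin{pmatrix}x&-xy\\1&-y\end{pmatrix}
\equiv\begin{pmatrix}1&0\\t^{-1}&0\end{pmatrix}\pmod p.
\end{equation}
This is the familiar splitting of the slope filtration over a perfect field.

\begin{prop}\label{prop:lower}
There are $F$-modules $M_0,M_1,\dots$ over $\Omega$, of rank $4$ and amplitude
at most $1$, with $\kappa(M_m)\leq m+\kappa(M_0)$ and the following property.
Some $\bv\in M_m\otimes\Gamma$ satisfies $F\bv\equiv\bv\pmod{p^m}$ but is not
congruent modulo $p$ to an element of $M_m$. Hence the conclusion of
Theorem~\ref{thm:main} for $M_m$ requires $c\geq m$.
\end{prop}
\begin{proof}
Take $g=1$ and $M_m=(\sigma^m)^*\End(P_1)$. Then $e(M_m)=q^me(M_0)$. Let $y_m$ be
the result of applying the second map in \eqref{eq:contract} $m$ times to $0$.
Then $y_m\in\sigma^{-m}(\Gamma)$ and $y_m\equiv y\pmod{p^{m+1}}$. Define $E_m$ by
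\eqref{eq:proj} with $y_m$ in place of $y$, and put $\bv=\sigma^m(E_m)$. This
element of $M_m\otimes\Gamma$ is congruent modulo $p^{m+1}$ to the fixed vector
$\sigma^m(E)$, so it has both properties.
\end{proof}

\begin{remark}\label{rem:base}
Corollary~\ref{cor:exact} fails if the reduction of the base is only assumed
normal, or only assumed to be a noetherian domain. For the first, the projector
$E$ is a counterexample over $W(k\llbracket t\rrbracket^{\perf})$. For the second,
take $q=p$ and $A=W(k)+t^2\Omega$, with $\sigma(t)=t^p+pt$. The column $(t,1)$ is
then fixed by the Frobenius with matrix
$\left(\begin{smallmatrix}1/p&-t^p/p\\0&1\end{smallmatrix}\right)$, although
$t\notin A$.
\end{remark}

We finish with Theorem~\ref{thm:witt}. The inequality $\theta<q$ in its proof is
analogous to the fibre bunching condition for linear cocycles in hyperbolic
dynamics.

\begin{proof}[Proof of Theorem~\ref{thm:witt}]
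Put $a=\log_pq$. Clearly (b) implies (c).

\emph{(c) implies (a).} If $g\geq a$, then $p^g\sigma^{-1}=p^{g-a}V^a$. The
second map in \eqref{eq:contract} therefore preserves the closed subset $VW(K)$
of $pW(K^{\perf})$. So $E$ is defined over $W(K)$, but not over $W(R)$.

Now let $s,s'\in\Sigma$ with $s'-s\geq a$, and choose a positive integer $b$ with
$bs,bs'\in\ZZ$. Form $P_g$ with respect to $\sigma^b$, taking $g=b(s'-s)\geq ab$,
and multiply its Frobenius by $p^{bs}$. The sum
$\bigoplus_{i=0}^{b-1}(\sigma^i)^*P_g$ is an $F$-module for $\sigma$, with $F$
permuting the summands cyclically. Its slopes are $s$ and $s'$. Its endomorphism
$\bigoplus_i\sigma^i(E)$ is defined over $W(K)$ and not over $W(R)$.

\emph{(a) implies (b).} As in the proof of Corollary~\ref{cor:pdiv}, we may assume
$R=k\llbracket t\rrbracket$. By passing to a direct sum, it suffices to treat
endomorphisms of one $F$-module, which is free since $W(R)$ is local. Let $\Phi$
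be its Frobenius matrix, and let $Y$ be a matrix over $W(K)$ with
$Y\Phi=\Phi\sigma(Y)$. Since $W(K)\cap\tA[1/p]=W(R)$, we must show that $Y$ has
entries in $\tA[1/p]$.

Let $|\cdot|$ be the $p$-adic norm on $\tE$, with $|p|=1/p$. Choose $\lambda$
with $\lambda(1)=1$ by Lemma~\ref{lem:forms}. It extends to an $\calE$-linear
projection $\tE\to\calE$ of norm $1$, so $|z-\lambda z|$ is the distance from $z$
to $\calE$. Put
\[
\|z\|=\sup_{d\geq0}\,q^d\,|\sigma^dz-\lambda\sigma^dz|\in[0,\infty].
\]
This function is ultrametric and lower semicontinuous, and it vanishes exactly on
$\calE$. It satisfies
\[
|z-\lambda z|\leq\|z\|,\qquad\|\sigma z\|\leq q^{-1}\|z\|,\qquad
\|zz'\|\leq\max\{|z|\,\|z'\|,\ \|z\|\,|z'|\}.
\]
It is finite on $W(K)[1/p]$. Indeed, an element of $W(K)$ is a sum
$\sum_iV^i(z_i)$ with $z_i\in\Gamma$, and $\sigma^dV^i(z_i)\in\Gamma$ for
$i\leq ad$. We extend $|\cdot|$ and $\|\cdot\|$ to matrices by taking maxima.

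Put $\theta=|\Phi|\,|\Phi^{-1}|\geq1$. The corresponding quantity for $F^b$ is
$O(p^{b\delta})$, where $\delta<a$ is the difference between the extreme slopes.
So after replacing $q,\sigma,F$ by powers, we may assume $\theta<q$. After
applying a power of $\sigma$ to $\Phi$ and $Y$, we may also assume
$\|\Phi\|\,|\Phi^{-1}|\leq q^{-1}$.

Let $\mathcal B$ be the set of matrices $X$ over $\tA[1/p]$ with $\lambda X=0$ and
$\|X\|\leq q^{-1}$. On the kernel of $\lambda$ we have $|X|\leq\|X\|$, so
$\mathcal B$ is complete for $\|\cdot\|$. For $X\in\mathcal B$, put
$Z=\Phi(1+\sigma X)$. Then $|Z^{\pm1}|=|\Phi^{\pm1}|$ and
\[
|Z-\lambda Z|\leq\|Z\|\leq\max\{\|\Phi\|,\ q^{-2}|\Phi|\}
\leq q^{-1}|\Phi^{-1}|^{-1}.
\]
Hence $\lambda Z$ is invertible over $\tA[1/p]\cap\calE=\Omega[1/p]$, with
$|(\lambda Z)^{\pm1}|=|\Phi^{\pm1}|$. It follows that
\[
T(X)=Z(\lambda Z)^{-1}-1
\]
lies in $\mathcal B$. If $X'\in\mathcal B$ gives $Z'$, then
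\[
T(X)-T(X')=(Z-Z')(\lambda Z)^{-1}
+Z'\bigl((\lambda Z)^{-1}-(\lambda Z')^{-1}\bigr).
\]
The two terms have $\|\cdot\|$ at most
\[
\max\{\|\Phi\|,\ q^{-1}|\Phi|\}\,|\Phi^{-1}|\,\|X-X'\|
\quad\text{and}\quad
\|Z'\|\,|\Phi^{-1}|^2\,|\Phi|\,\|X-X'\|,
\]
respectively. Both bounds are at most $(\theta/q)\|X-X'\|$. So $T$ has a fixed
point $X$.

Put $U=1+X$. Then $\Phi_0=U^{-1}\Phi\sigma(U)=\lambda Z$ is an invertible matrix
over $\Omega[1/p]$. The geometric series shows that $\|U^{-1}\|<\infty$. So
$Y_0=U^{-1}YU$ has $\|Y_0\|<\infty$, and it satisfies
$Y_0=\Phi_0\sigma(Y_0)\Phi_0^{-1}$. Thus $\|Y_0\|\leq(\theta/q)\|Y_0\|$, which
forces $Y_0$ to have entries in $\calE$. By Corollary~\ref{cor:exact}, its entries
lie in $\Omega[1/p]$. Hence $Y$ has entries in $\tA[1/p]$.
\end{proof}

\begin{thebibliography}{Ke3}

\bibitem[BM]{BM}
P. Berthelot and W. Messing, Th\'eorie de Dieudonn\'e cristalline III:
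th\'eor\`emes d'\'equivalence et de pleine fid\'elit\'e, in \textit{The
Grothendieck Festschrift, Vol.~I}, Birkh\"auser, 1990, 173--247.

\bibitem[Bo]{Bo}
M.V. Bondarko, The generic fibre of finite group schemes; a ``finite wild''
criterion for good reduction of abelian varieties, \textit{Izv. Math.}
\textbf{70} (2006), 661--691.

\bibitem[DA]{DA}
M. D'Addezio, Parabolicity conjecture of $F$-isocrystals, \textit{Ann. of Math.}
\textbf{198} (2023), 619--656.

\bibitem[dJ]{dJ}
A.J. de~Jong, Homomorphisms of Barsotti-Tate groups and crystals in positive
characteristic, \textit{Invent. Math.} \textbf{134} (1998), 301--333.

\bibitem[Ke1]{Ke1}
K.S. Kedlaya, A $p$-adic local monodromy theorem, \textit{Ann. of Math.}
\textbf{160} (2004), 93--184.

\bibitem[Ke2]{Ke2}
K.S. Kedlaya, Full faithfulness for overconvergent $F$-isocrystals, in
\textit{Geometric Aspects of Dwork Theory, Vol.~II}, de Gruyter, 2004, 819--835.

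\bibitem[Ke3]{Ke3}
K.S. Kedlaya, Frobenius modules and de Jong's theorem,
\texttt{arXiv:math/0402420}.

\bibitem[La]{La}
G. Laumon, \textit{Cohomology of Drinfeld Modular Varieties, Part~I}, Cambridge
University Press, 1996.

\bibitem[Li]{Li}
T. Liu, Torsion $p$-adic Galois representations and a conjecture of Fontaine,
\textit{Ann. Sci. \'Ec. Norm. Sup.} \textbf{40} (2007), 633--674.

\bibitem[MP]{MP}
M. Mornev and R. Pink, Weil representations associated to isocrystals over
function fields, \texttt{arXiv:2507.20807}.

\bibitem[VZ]{VZ}
A. Vasiu and Th.\ Zink, Boundedness results for finite flat group schemes over
discrete valuation rings of mixed characteristic, \textit{J. Number Theory}
\textbf{132} (2012), 2003--2019.

\bibitem[Z]{Z}
Th.\ Zink, On the slope filtration, \textit{Duke Math. J.} \textbf{109} (2001),
79--95.

\end{thebibliography}
\end{document}
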